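\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\rmd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Qcal}{\mathcal{Q}}
\newcommand{\Vcal}{\mathcal{V}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\Lbar}{\overline{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\interior}{int}

\title{Bass martingales select a local volatility in every dimension}
\author{Claude}
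\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
On the line, Dupire's formula recovers a local volatility from the marginals of a martingale.
In higher dimensions the marginals leave the volatility undetermined.
We prove a Brenier theorem for this problem.
If a family of positive densities on a convex domain of $\R^d$ is differentiable in time and increases non-degenerately in convex order, then there are convex functions $v_t$ such that
\[
    \rmd X_t=\bigl(\nabla^2v_t(X_t)\bigr)^{-1}\,\rmd B_t
\]
has a solution with these marginals.
Among all martingales with these marginals, the solutions of this equation are exactly those closest to Brownian motion.
The volatilities of the Bass interpolations converge to $(\nabla^2v_t)^{-1}$ along every sequence of time grids with vanishing mesh, and all limit points of the interpolations solve the equation.
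For smooth marginals in the plane, the solution is unique and Markov, and the Bass interpolations converge to it in law.
The same holds in any dimension in which the volatility is locally bounded.

The main step is an estimate for the set where a function differs from its convex envelope.
It shows that no variance is lost to jumps in the limit.
\end{abstract}

\noindent{\small\textbf{Keywords:} Martingale optimal transport; Bass martingales; stretched Brownian motion; local volatility; Dupire's formula; peacocks.\par}

\section{Introduction}\label{sec:introduction}

Throughout, $D\subseteq\R^d$ is open and convex, and $(\mu_t)_{t\in[0,1]}$ is a \emph{peacock} on $D$.
By this we mean a weakly continuous family of probability measures with finite second moments which increases in convex order.
For matrices we write $A:P=\tr(A^\top P)$ and $|A|^2=A:A$.
An \emph{It\^o martingale} is a square-integrable martingale $X_t=X_0+\int_0^t\beta_s\,\rmd B_s$ on some filtered probability space carrying a $d$-dimensional Brownian motion $B$.
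It is \emph{calibrated} if $X_t\sim\mu_t$ for all $t$.

Suppose that $\mu_t$ has density $\rho_t$.
If a model $\rmd X_t=\sigma_t(X_t)\,\rmd B_t$ with symmetric $\sigma$ is calibrated, then
\begin{equation}\label{eq:dupire}\tag{Dupire}
    \partial_t\rho_t=\frac12\sum_{i,j}\partial_i\partial_j\bigl((\sigma_t^2)_{ij}\,\rho_t\bigr).
\end{equation}
For $d=1$, two integrations give Dupire's formula $\sigma^2=2\partial_tC/\partial_{kk}C$ in terms of the call prices $C(t,k)=\int(x-k)_+\,\mu_t(\rmd x)$~\cite{Du94}.
For $d\ge2$, there is one equation for $d(d+1)/2$ unknowns, and a selection principle is needed.
In classical transport the corresponding principle is Brenier's theorem~\cite{Br91}: the map closest to the identity is given by a single convex function.

For two marginals, the martingale counterpart of Brenier's map is stretched Brownian motion (sBM), the martingale closest to Brownian motion~\cite{BaBeHuKa20,Lo18}.
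Between irreducible marginals it is a Bass martingale~\cite{BaBeScTs26}.
Beiglb\"ock, Hasenbichler and Pammer~\cite{BeHaPa26} recently found that this theory is delicate for $d\ge2$: Bass martingales can be non-optimal, and sBM can be unstable under perturbations of the marginals.
We ask whether sBM nevertheless produces a canonical local volatility when all marginals are prescribed.
The relevant version of the martingale Benamou--Brenier problem is
\begin{equation}\label{eq:mBB}\tag{mBB}
    \sup\Bigl\{\E\int_0^1\tr\beta_t\,\rmd t:\ X\text{ is a calibrated It\^o martingale}\Bigr\}.
\end{equation}
The marginals fix $\E\int_0^1|\beta_t|^2\,\rmd t$, so this is the same as minimizing $\E\int_0^1|\beta_t-I|^2\,\rmd t$.

Let $\Qcal$ be the cone of convex functions $\R^d\to\R$ of at most quadratic growth, and let $\Qcal^\infty=\Qcal\cap C^\infty$.

\begin{definition}[Regular peacocks]\label{def:regular}
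A peacock is \emph{regular} if the following two conditions hold.
\begin{itemize}
\item[(R1)] For $0<t<1$, $\mu_t$ has a continuous and positive density $\rho_t$ on $D$.
There is a Borel function $\dot\rho$ such that, for $0<s<t<1$,
\[
    \int_s^t\!\!\int_D(1+|x|^2)|\dot\rho_r(x)|\,\rmd x\,\rmd r<\infty,
    \qquad
    \rho_t-\rho_s=\int_s^t\dot\rho_r\,\rmd r\quad\text{a.e.}
\]
\item[(R2)] For almost every $t$ and every compact $K\subset D$, there is $c_{t,K}>0$ such that
\[
    \int_Df\,\dot\rho_t\,\rmd x\ge c_{t,K}\int_K\Delta f\,\rmd x,
    \qquad f\in\Qcal^\infty.
\]
\end{itemize}
\end{definition}

For $d=1$, condition (R2) says that $\partial_tC>0$ on $D$, which is the usual hypothesis in Dupire's formula.
In any dimension, given (R1), it follows from It\^o's formula if the marginals come from some It\^o martingale with $\beta_t\beta_t^\top\ge c(t,X_t)I$, where $c$ is continuous and positive.
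No bounds on $\rho$ or $\dot\rho/\rho$ near $\partial D$ or at infinity are assumed, and $\mu_0$ may be a Dirac mass.

For a convex function $v$, we denote by $\nabla^2v$ its Alexandrov Hessian, which exists almost everywhere.

\begin{theorem}[Main result]\label{thm:main}
Let $d\ge1$ and let $(\mu_t)$ be regular.
There exist convex functions $v_t:D\to\R$ and a Borel field $\sigma$ of positive definite matrices such that, for almost every $t$,
\[
    \sigma_t=(\nabla^2v_t)^{-1}\quad\text{a.e.\ on }D
\]
and \eqref{eq:dupire} holds in the sense of distributions.
The equation
\begin{equation}\label{eq:LV}\tag{LV}
    \rmd X_t=\sigma_t(X_t)\,\rmd B_t
\end{equation}
has a calibrated weak solution.
A calibrated It\^o martingale is optimal for \eqref{eq:mBB} if and only if it solves \eqref{eq:LV}.
\end{theorem}

The last assertion determines $\sigma$ up to a null set.
We call $\sigma$ the \emph{stretched volatility} of the peacock.
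For $d=1$ it is Dupire's volatility.
For $d\ge2$, the theorem turns \eqref{eq:dupire} into one equation for one convex unknown, in analogy with the Monge--Amp\`ere equation.

\subsection*{Convergence of Bass interpolations}

Given a partition $0=t_0<\dots<t_N=1$, run sBM from $\mu_{t_k}$ to $\mu_{t_{k+1}}$ on each interval $[t_k,t_{k+1}]$, after rescaling time, and concatenate the pieces.
We call the result the \emph{Bass interpolation}.
It is the multi-asset version of the calibration model of Conze and Henry-Labord\`ere~\cite{CoHe21}.
We use only its defining property~\cite{BaBeHuKa20}: it maximizes $\E\int_0^1\tr\beta_t\,\rmd t$ among It\^o martingales with $X_{t_k}\sim\mu_{t_k}$ for all $k$.

\begin{theorem}[Convergence]\label{thm:convergence}
Let $(\mu_t)$ be regular, and let $\rmd X^n_t=\beta^n_t\,\rmd B^n_t$ be the Bass interpolations along any sequence of partitions with mesh tending to zero.
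Let $X$ be a calibrated solution of \eqref{eq:LV}, and let $U$ be an independent uniform time in $[0,1]$.
Then
\[
    \Law\bigl(U,X^n_U,\beta^n_U\bigr)\longrightarrow\Law\bigl(U,X_U,\sigma_U(X_U)\bigr)
\]
in the quadratic Wasserstein distance $\Wcal_2$.
The laws of $(X^n,B^n)$ are tight on $C([0,1];\R^{2d})$, and every limit point is a calibrated solution of \eqref{eq:LV}.
\end{theorem}

\subsection*{Uniqueness and the Markov property}

We call a regular peacock \emph{smooth} if, in addition:
\begin{itemize}
\item $\rho_t,\dot\rho_t\in C^2(D)$, and $\rho$, $1/\rho$, $\dot\rho$ and their first two space derivatives are locally bounded on $(0,1)\times D$;
\item $\int|x|^2\dot\rho_t\,\rmd x$ and, for each $K$, $1/c_{t,K}$ are locally bounded in $t\in(0,1)$.
\end{itemize}
Finite mixtures of non-degenerate Bachelier marginals on $\R^d$ are examples.
So are finite mixtures of non-degenerate Black--Scholes marginals on $(0,\infty)^d$.

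\begin{theorem}[Uniqueness]\label{thm:uniqueness}
Let $(\mu_t)$ be smooth.
Suppose that $d\le2$, or that $\sigma$ is locally bounded on $(0,1)\times D$.
Then the optimizer $(X,B)$ of \eqref{eq:mBB} is unique in law.
For $0<s<t<1$, the variable $X_t$ is a measurable function of $X_s$ and $(B_r-B_s)_{s\le r\le t}$.
In particular, $X$ is a Markov process, and the Bass interpolations converge to it in law on $C([0,1];\R^d)$.
\end{theorem}

For $d\ge3$ we do not prove uniqueness in law without the boundedness assumption.
In those dimensions the unconditional results are Theorems~\ref{thm:main} and~\ref{thm:convergence}, which give uniqueness and convergence of the volatility.

\subsection*{Duality, Jensen gaps, and the convexity constraint}

For a positive definite matrix $P$ and any matrix $b$,
\begin{equation}\label{eq:square}
    \tr b+\tfrac12\bigl|P^{1/2}(b-P^{-1})\bigr|^2
    =\tfrac12\tr P^{-1}+\tfrac12\,bb^\top:P.
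\end{equation}
Taking $P=\nabla^2v$ suggests that $v_t$ should solve
\begin{equation}\label{eq:dual}\tag{dmBB}
    \inf_{v\text{ convex}}\Bigl\{\frac12\int\tr(\nabla^2v)^{-1}\,\rho_t\,\rmd x+\int v\,\dot\rho_t\,\rmd x\Bigr\}.
\end{equation}
The formal Euler--Lagrange equation of this problem is \eqref{eq:dupire}.
There are two obstacles to making this rigorous.

First, a minimizer need not be integrable.
The second term in \eqref{eq:dual} is an infinitesimal Jensen gap, and by~\cite{BeHaPa26} the Jensen gap of a non-integrable convex function can depend on the martingale when $d\ge2$.
We therefore work with the lower semicontinuous relaxation of this term.
The resulting potentials have the additional property that their own model realizes the largest gap: every calibrated It\^o martingale satisfies
\begin{equation}\label{eq:maximal.gap}
    \E\int_0^1\beta_t\beta_t^\top:\nabla^2v_t(X_t)\,\rmd t
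    \le\int_0^1\!\!\int\sigma_t^2:\nabla^2v_t\,\rmd\mu_t\,\rmd t.
\end{equation}
By \eqref{eq:square}, a calibrated model with inverse-Hessian volatility is optimal whenever it has this property.
We do not claim that the inverse-Hessian form alone suffices.

The second obstacle is the main one.
The objective in \eqref{eq:mBB} grows only like the square root of the covariance.
A maximizing sequence could therefore spend part of its variance on jumps or on null sets.
Some peacocks force this, for instance $(1-t)\delta_0+\frac t2(\delta_{-1}+\delta_1)$.
In \eqref{eq:dual}, the lost variance appears as a Lagrange multiplier for the convexity constraint.
We show that the multiplier vanishes by means of the following estimate.
Here $|\cdot|$ is Lebesgue measure and $\lambda_{\min}$ is the smallest eigenvalue.

\begin{lemma}[Non-contact sets]\label{lem:contact}
Let $K\subset\R^d$ be a convex body and $\lambda>0$.
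Let $u\in C(K)$ be such that $u+\frac\lambda2|x|^2$ is convex, and let $w$ be the convex envelope of $u$ on $K$.
Then
\[
    |\{w<u\}|\le d\,4^{d+1}\,\bigl|\{x\in K:\lambda_{\min}(\nabla^2u(x))\le512\,d\lambda\}\bigr|.
\]
\end{lemma}

\subsection*{Related literature}

On the line, Kellerer~\cite{Ke72} proved that every peacock is matched by a Markov martingale, and Lowther~\cite{Lo08} established continuity and uniqueness results.
Gy\"ongy~\cite{Gy86} showed how to replace a given non-degenerate It\^o process by a diffusion with the same marginals.
The survey~\cite{BePaSc22} describes these developments.
For the link between Bass interpolations and Dupire's one-dimensional model, see~\cite{BePaSc22,AcMaPa25}.
One-dimensional martingale transport with all marginals prescribed is treated in~\cite{HeTaTo16}.

The closest multidimensional result is due to Pammer, Robinson and Schachermayer~\cite{PaRoSc22}.
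After convolving a peacock with Gaussians, they obtain a calibrated Feller diffusion by applying a compactness argument to smoothed sBM interpolations.
They also show that calibrated diffusions are not unique in the plane.
Their coefficients are more regular than ours, but they are tied to the Gaussian convolution and are not characterized by an optimality property.
Dynamic duality for martingale transport and its use in calibration are developed in~\cite{HuTr19,GuLoWa19}.
The existence of a process with given Fokker--Planck marginals is the superposition principle~\cite{Fi08,Tr16}.
Its Markovian refinements under uniqueness hypotheses are studied in~\cite{BeCiRo26}.

Problem \eqref{eq:dual} resembles Donaldson's functional for Abreu's equation~\cite{Ab98,Do02}, in which $-\log\det\nabla^2v$ replaces $\tr(\nabla^2v)^{-1}$.
Multipliers for the convexity constraint were described by Lions~\cite{Li98}.
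The volume estimate in the first step of the proof of Lemma~\ref{lem:contact} is a variant of the estimates of Caravenna and Daneri~\cite{CaDa10} for faces of convex functions.
Correcting a test function on a small set is the idea of Lipschitz truncation; see~\cite{Le93}.
Our pathwise uniqueness argument follows the maximal-function method of Crippa and De Lellis~\cite{CrDe08}, as used for stochastic equations in~\cite{ChJa18}, with a logarithmic modulus as in~\cite{FaZh05}.
For Alexandrov's theorem, the area formula and basic Sobolev theory we refer to~\cite{EvGa15}.

\section{Convex potentials without integrability}\label{sec:potentials}

In this section and the next, time is fixed.
Thus $\rho$ is a continuous positive probability density on $D$, and $g$, which stands for $\dot\rho_t$, satisfies $\int_D(1+|x|^2)|g|\,\rmd x<\infty$.
We put $L(f):=\int_Dfg\,\rmd x$ and assume that, for every compact $K\subset D$,
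\begin{equation}\label{eq:coercive}
    L(f)\ge c_K\int_K\Delta f\,\rmd x,\qquad f\in\Qcal^\infty,
\end{equation}
with $c_K>0$.
In particular, $L$ is nonnegative on $\Qcal$ and vanishes on affine functions.
A measurable field $a$ of positive semidefinite matrices is a \emph{subsolution} if
\[
    \frac12\int a:\nabla^2f\,\rho\,\rmd x\le L(f),\qquad f\in\Qcal^\infty.
\]

Let $\Vcal$ be the set of finite convex functions on $D$, with the topology of locally uniform convergence.
For $v\in\Vcal$, define
\[
    \Ecal(v):=\frac12\int_D\tr(\nabla^2v)^{-1}\rho\,\rmd x,
    \qquad
    \Lbar(v):=\inf\Bigl\{\liminf_nL(f_n):f_n\in\Qcal,\ f_n\to v\text{ in }\Vcal\Bigr\},
\]
where $\tr P^{-1}=\infty$ for singular $P$.
By mollification, the $f_n$ may be taken smooth.
The functional $\Lbar$ is nonnegative, lower semicontinuous, subadditive and positively homogeneous, and $\Lbar\le L$ on $\Qcal$.
Adding an affine function changes neither $\Ecal$ nor $\Lbar$.

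\begin{lemma}\label{lem:compactness}
The functional $\Ecal$ is lower semicontinuous on $\Vcal$.
Moreover, fix $x_0\in D$.
If $\Lbar(v)<\infty$, then after subtracting an affine function, $v(x_0)=0$ and $v$ has Lipschitz constant at most $C_K\Lbar(v)$ on each compact $K\subset D$.
Here $C_K$ depends only on $K$, $x_0$, $D$ and the constants in \eqref{eq:coercive}.
\end{lemma}

\begin{proof}
Let $v_n\to v$ and let $\eta$ be a standard mollifier.
The function $P\mapsto\tr P^{-1}$ is convex and decreasing, and $\nabla^2(v_n*\eta)\ge(\nabla^2v_n)*\eta$.
Hence Jensen's inequality gives
\[
    \tr\bigl(\nabla^2(v_n*\eta)\bigr)^{-1}\le\bigl(\tr(\nabla^2v_n)^{-1}\bigr)*\eta.
\]
Fix a compact $K\subset D$ and $c<1$.
If the radius of $\eta$ is small, then $(c\mathbf1_K\rho)*\eta\le\rho$, and Fatou's lemma yields
\[
    \frac c2\int_K\tr\bigl(\nabla^2(v*\eta)\bigr)^{-1}\rho\,\rmd x\le\liminf_n\Ecal(v_n).
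\]
As the radius tends to zero, $\nabla^2(v*\eta)\to\nabla^2v$ almost everywhere.
We apply Fatou's lemma again and let $c\uparrow1$ and $K\uparrow D$.

For the second claim, choose a convex body $K'\subset D$ whose interior contains $K$ and $x_0$.
For $f\in\Qcal^\infty$ we have $|\nabla^2f|\le\Delta f$.
By Poincar\'e's inequality and \eqref{eq:coercive}, there is an affine $\ell$ with $\|f-\ell\|_{L^1(K')}\le CL(f)$.
The interior gradient estimate for convex functions then bounds $|\nabla f-\nabla f(x_0)|$ by $C_KL(f)$ on the convex hull of $K$.
It remains to pass to the limit along a sequence realizing $\Lbar(v)$.
\end{proof}

The next lemma shows that the relaxation does not interfere with local variations, and that it dominates the Jensen gap of every subsolution.

\begin{lemma}\label{lem:gluing}
Let $v\in\Vcal$ with $\Lbar(v)<\infty$.
\begin{itemize}
\item[(i)] If $w\in\Vcal$ equals $v$ outside a compact subset of $D$, then $\Lbar(w)\le\Lbar(v)+\int(w-v)g\,\rmd x$.
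\item[(ii)] If $a$ is a subsolution, then $\frac12\int a:\nabla^2v\,\rho\,\rmd x\le\Lbar(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $K\subset D$ be a convex body outside which $w=v$.
Write $K_r:=\{\dist(\cdot,K)\le r\}$, fix $r>0$ with $K_{3r}\subset D$, and put $q:=\dist(\cdot,K)-r$.
Take $f_n\in\Qcal$ with $f_n\to v$ and $L(f_n)\to\Lbar(v)$.
Let $w_n$ be convex functions on $K_{3r}$ converging uniformly to $w$.
Choose $\eps_n\to0$ such that $|f_n-w_n|<\eps_nr$ on $K_{2r}\setminus\interior K$, and set
\[
    h_n:=\begin{cases}
        w_n&\text{on }K,\\
        \max(w_n,f_n+\eps_nq)&\text{on }K_{2r}\setminus K,\\
        f_n+\eps_nq&\text{on }\R^d\setminus K_{2r}.
    \end{cases}
\]
Then $h_n=w_n$ near $\partial K$ and $h_n=f_n+\eps_nq$ near $\partial K_{2r}$.
Thus $h_n$ is locally convex, so $h_n\in\Qcal$.
Moreover, $h_n\to w$ in $\Vcal$ and $L(h_n)\to\Lbar(v)+\int(w-v)g\,\rmd x$.
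The choice $w_n=w$ proves (i).

For (ii), take $w=v$, let $K$ be arbitrary, and let $w_n$ be mollifications of $v$.
Testing the subsolution with mollifications of $h_n$ gives
$\frac12\int_Ka:\nabla^2w_n\,\rho\,\rmd x\le L(h_n)$.
Let $n\to\infty$, using Fatou's lemma, and then let $K\uparrow D$.
\end{proof}

\begin{proposition}[The potential]\label{prop:potential}
The functional $\Ecal+\Lbar$ has a minimizer $v\in\Vcal$, and $\sigma:=(\nabla^2v)^{-1}$ has the following properties.
\begin{itemize}
\item[(i)] If $w\in\Vcal$ equals $v$ outside a compact subset of $D$, then $\Ecal(w)-\Ecal(v)+\int(w-v)g\,\rmd x\ge0$.
\item[(ii)] The field $\sigma^2$ is a subsolution. In particular, $\int|\sigma|^2\rho\,\rmd x\le L(|x|^2)$.
\item[(iii)] Let $Y\sim\rho\,\rmd x$, and let $b$ be a random matrix with $\frac12\E[bb^\top:\nabla^2f(Y)]\le L(f)$ for all $f\in\Qcal^\infty$. Then $\E[bb^\top:\nabla^2v(Y)]\le\int\tr\sigma\,\rho\,\rmd x$ and
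\[
    \E[\tr b]+\tfrac12\E\bigl[|\sigma(Y)^{-1/2}(b-\sigma(Y))|^2\bigr]\le\int\tr\sigma\,\rho\,\rmd x.
\]
\end{itemize}
\end{proposition}

\begin{proof}
The infimum is at most $d/4+L(|x|^2)$, as the function $|x|^2$ shows.
A minimizer exists by Lemma~\ref{lem:compactness}, and its Hessian is invertible almost everywhere because $\Ecal(v)<\infty$.
Property (i) follows from Lemma~\ref{lem:gluing}(i).

For $f\in\Qcal^\infty$ and $\lambda>0$, minimality gives $\Ecal(v)-\Ecal(v+\lambda f)\le\lambda L(f)$.
The integrand on the left is nonnegative.
After division by $\lambda$, it tends to $\frac12\sigma^2:\nabla^2f\,\rho$ as $\lambda\downarrow0$.
Fatou's lemma proves (ii).

The function $\lambda\mapsto\Ecal(v)/\lambda+\lambda\Lbar(v)$ is minimal at $\lambda=1$.
Therefore $\Lbar(v)=\Ecal(v)=\frac12\int\tr\sigma\,\rho\,\rmd x$.
Lemma~\ref{lem:gluing}(ii), applied to $a(x)=\E[bb^\top\mid Y=x]$, gives the first inequality in (iii).
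The second follows from \eqref{eq:square} with $P=\nabla^2v(Y)$.
\end{proof}

\section{The convexity constraint is inactive}\label{sec:inactive}

We now show that the subsolution $\sigma^2$ is a solution.
We begin with the estimate for non-contact sets.
The idea is that $u$ has small curvature along the faces of its envelope, and that moving points along these faces cannot compress volume by much.

\begin{proof}[Proof of Lemma~\ref{lem:contact}]
The envelope $w$ is lower semicontinuous, and $w(y)$ is the minimum of $\sum_it_iu(y_i)$ over all representations of $y$ as a convex combination $\sum_it_iy_i$ of points of $K$.
Let $W$ be the set of $x\in\interior K$ at which $w$ is differentiable and $w(x)<u(x)$.
It differs from $\{w<u\}$ by a null set.
For $x\in W$, let $\ell_x$ be the tangent affine function of $w$ at $x$, and put
\[
    F_x:=\{y\in K:w(y)=\ell_x(y)\},\qquad\delta_x:=\diam F_x.
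\]
The face $F_x$ is compact and convex.
Each of its points is a convex combination of points of $F_x$ at which $u=\ell_x$.
Hence $\delta_x>0$, and convexity of $u+\frac\lambda2|\cdot|^2$ gives
\begin{equation}\label{eq:flat}
    0\le u-\ell_x\le\tfrac\lambda2\delta_x^2\quad\text{on }F_x.
\end{equation}
For $e\in\R^d$, let $y_e(x)$ be the point of $F_x$ nearest to $x+e$, and set $T_{e,s}(x):=(1-s)x+s\,y_e(x)$.

\smallskip\noindent\emph{Step 1.}
We claim that, for $0<s<1$ and every open set $O$,
\begin{equation}\label{eq:compression}
    |\{x\in W:T_{e,s}(x)\in O\}|\le(1-s)^{-d}|O|.
\end{equation}
For $\eps>0$, consider the convex $C^{1,1}$ functions
\[
    \varphi(p):=\max_{y\in K}\bigl\{p\cdot y-w(y)-\tfrac\eps2|y|^2\bigr\},
    \qquad
    \varphi_s:=(1-s)\varphi+s\,\varphi(\cdot+\eps e).
\]
For $x\in W$, put $p(x):=\nabla w(x)+\eps x$.
Then $\nabla\varphi(p(x))=x$, while $\nabla\varphi(p(x)+\eps e)$ is the minimizer over $K$ of
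\[
    y\longmapsto\eps^{-1}(w-\ell_x)(y)+\tfrac12|y-x-e|^2.
\]
This minimizer converges to $y_e(x)$ as $\eps\downarrow0$.
Thus $T^\eps:=\nabla\varphi_s\circ p$ converges pointwise to $T_{e,s}$, which also shows that $y_e$ is Borel.

Let $P:=(\nabla\varphi_s)^{-1}(O)$.
Almost every point has at most one preimage under the gradient of a convex function, and $\nabla^2\varphi_s\ge(1-s)\nabla^2\varphi$.
The area formula therefore gives
\[
    |O|\ge\int_P\det\nabla^2\varphi_s\ge(1-s)^d\int_P\det\nabla^2\varphi=(1-s)^d|\nabla\varphi(P)|.
\]
The set $\nabla\varphi(P)$ contains $\{x\in W:T^\eps(x)\in O\}$.
Since $O$ is open, Fatou's lemma yields \eqref{eq:compression}.

\smallskip\noindent\emph{Step 2.}
Let $R:=2\sqrt d\,\diam K$, and let $e$ range over the $2d$ vectors $\pm Re_i$.
Fix $x\in W$ and write $\delta=\delta_x$.
There is $y\in F_x$ with $|y-x|\ge\delta/2$, and then one of these vectors satisfies $e\cdot(y-x)\ge R\delta/(2\sqrt d)$.
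From $|y_e(x)-x-e|\le|y-x-e|$ we obtain
\begin{equation}\label{eq:long}
    R\,|y_e(x)-x|\ge e\cdot(y-x)-\tfrac12\delta^2\ge\frac{R\delta}{4\sqrt d}.
\end{equation}
The function
\[
    k(s):=(u-\ell_x)(T_{e,s}(x))+\tfrac\lambda2\delta^2s^2
\]
is convex on $[0,1]$ and, by \eqref{eq:flat}, takes values in $[0,\lambda\delta^2]$.
Its slopes on $[\frac14,\frac34]$ are bounded by $4\lambda\delta^2$ in absolute value, so $\int_{1/4}^{3/4}k''\,\rmd s\le8\lambda\delta^2$.
Hence $k''(s)\le32\lambda\delta^2$ on a subset of $[\frac14,\frac34]$ of measure at least $\frac14$.

Let $N$ be the set of points of $\interior K$ at which either $u$ has no second-order expansion or $\lambda_{\min}(\nabla^2u)\le512\,d\lambda$.
By \eqref{eq:long}, $T_{e,s}(x)\in N$ whenever $k''(s)\le32\lambda\delta^2$.
For every open $O\supseteq N$, Fubini's theorem and \eqref{eq:compression} now give
\[
    \tfrac14|W|\le\sum_e\int_{1/4}^{3/4}|\{x\in W:T_{e,s}(x)\in O\}|\,\rmd s\le d\,4^d|O|.
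\]
The claim follows by taking the infimum over $O$ and using Alexandrov's theorem.
\end{proof}

\begin{proposition}[Euler--Lagrange equation]\label{prop:EL}
Let $v$ and $\sigma$ be as in Proposition~\ref{prop:potential}.
For every $\phi\in C^\infty(\R^d)$ with bounded Hessian,
\[
    \frac12\int\sigma^2:\nabla^2\phi\,\rho\,\rmd x=\int\phi\,g\,\rmd x.
\]
\end{proposition}

\begin{proof}
We first prove the one-sided inequality
\begin{equation}\label{eq:one.sided}
    \frac12\int\sigma^2:\nabla^2\theta\,\rho\,\rmd x\le\int\theta\,g\,\rmd x,
    \qquad0\le\theta\in C_c^\infty(D).
\end{equation}
We may assume that $-I\le\nabla^2\theta\le I$.
Let $K\subset D$ be a convex body whose interior contains the support of $\theta$.
For $\lambda>0$, let $w_\lambda$ be the convex envelope of $v+\lambda\theta$ on $K$.
Because $\theta\ge0$, we have $v\le w_\lambda\le v+\lambda\theta$.
Thus $w_\lambda=v$ near $\partial K$, and $w_\lambda$ extends by $v$ to an element of $\Vcal$.

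Put $W_\lambda:=\{w_\lambda<v+\lambda\theta\}$.
By Proposition~\ref{prop:potential}(ii), $\sigma\in L^2(K)$.
Lemma~\ref{lem:contact} and Chebyshev's inequality give
\[
    |W_\lambda|\le d\,4^{d+1}\Bigl|\Bigl\{x\in K:|\sigma(x)|\ge\frac1{(512\,d+1)\lambda}\Bigr\}\Bigr|\le C\lambda^2.
\]
By the Cauchy--Schwarz inequality, it follows that
\begin{equation}\label{eq:negligible}
    \frac1\lambda\int_{W_\lambda}\tr\sigma\,\rho\,\rmd x
    \le C\Bigl(\int_{W_\lambda}|\sigma|^2\,\rmd x\Bigr)^{1/2}\longrightarrow0
    \qquad(\lambda\downarrow0).
\end{equation}

We use the competitor $v_\lambda:=\frac12(v+w_\lambda)$.
Since $\nabla^2v_\lambda\ge\frac12\nabla^2v$, the matrix $\sigma_\lambda:=(\nabla^2v_\lambda)^{-1}$ satisfies $\sigma_\lambda\le2\sigma$.
Outside $W_\lambda$ we have $v_\lambda=v+\frac\lambda2\theta$, and the Hessians of the two sides agree almost everywhere on that set.
There,
\[
    \frac{\tr\sigma_\lambda-\tr\sigma}\lambda=-\frac12\tr\bigl(\sigma_\lambda\nabla^2\theta\,\sigma\bigr).
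\]
The right-hand side is bounded by $|\sigma|^2$ in absolute value.
Dominated convergence outside $W_\lambda$ and \eqref{eq:negligible} on $W_\lambda$ show that
\[
    \frac{\Ecal(v_\lambda)-\Ecal(v)}\lambda\longrightarrow-\frac14\int\sigma^2:\nabla^2\theta\,\rho\,\rmd x.
\]
Also, $(v_\lambda-v)/\lambda$ lies between $0$ and $\theta/2$, and equals $\theta/2$ outside $W_\lambda$.
Hence $\lambda^{-1}\int(v_\lambda-v)g\,\rmd x\to\frac12\int\theta g\,\rmd x$.
Proposition~\ref{prop:potential}(i) now gives \eqref{eq:one.sided}.

Next we show that no variance is lost.
Let $p_D$ be the gauge of $D$ with respect to one of its points.
It is convex and Lipschitz, and $D=\{p_D<1\}$.
Fix $M>0$.
Mollifying $M(2-k(1-p_D))_+$ gives nonnegative $f_k\in\Qcal^\infty$ which are uniformly bounded on $D$, tend to zero on $D$, and satisfy $f_k\ge M$ on $\{p_D\ge1-1/k\}$.
Let $\chi$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$ and $\chi'=1$ on $[1,\infty)$.
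Then $\theta:=\chi(M-|x|^2-f_k)$ is nonnegative, has compact support in $D$, and satisfies $\nabla^2\theta\ge-2I-\nabla^2f_k$.
By \eqref{eq:one.sided} and the subsolution property,
\[
    -\int|\sigma|^2\rho\,\rmd x-L(f_k)
    \le\int\bigl[\chi(M-|x|^2-f_k)-\chi(M)\bigr]g\,\rmd x,
\]
where we used $\int g\,\rmd x=0$.
Let $k\to\infty$ and then $M\to\infty$.
Dominated convergence gives $\int|\sigma|^2\rho\,\rmd x\ge L(|x|^2)$.
So the subsolution inequality for $|x|^2$ is an equality.

Finally, scale $\phi$ so that both functions $|x|^2\pm\phi$ are convex.
Their subsolution inequalities add up to an equality, and so each of them is an equality.
\end{proof}

\section{From Bass martingales to local volatility}\label{sec:dynamics}

Let $(\mu_t)$ be regular.
The preceding sections apply to $(\rho_t,\dot\rho_t)$ for almost every $t$, and yield $L_t$, $v_t$ and $\sigma_t$.

We first record a countability statement.
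For each $k\in\mathbb N$, choose a countable $C^2_{\rm loc}$-dense subset of $\{f\in\Qcal^\infty:|f|\le k(1+|x|^2)\}$, and let $\Qcal_0$ be the union of these sets.
By Fatou's lemma and dominated convergence, it suffices to check the hypothesis of Proposition~\ref{prop:potential}(iii) for $f\in\Qcal_0$.

By Proposition~\ref{prop:potential}(ii) and (iii), $\sqrt{\rho_t}\,\sigma_t$ is the unique maximizer of $\int\tr b\,\sqrt{\rho_t}\,\rmd x$ among the $b\in L^2(D;\R^{d\times d})$ with $\frac12\int bb^\top:\nabla^2f\,\rmd x\le L_t(f)$ for all $f\in\Qcal_0$.
Both the objective and the constraint are Borel in $(t,b)$.
By the measurable projection theorem, the maximal value and then the maximizer are Lebesgue measurable in $t$.
Hence $\sigma$ has a jointly Borel version.
We set $\sigma=I$ outside $D$ and on the exceptional null set.

The curve $(\mu_t)$ is $\Wcal_2$-continuous, since $\int(|x|^2-R)_+\,\rmd\mu_t\le\int(|x|^2-R)_+\,\rmd\mu_1$ for all $R$.
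Integrating Proposition~\ref{prop:EL} in time therefore gives, for $0\le s\le t\le1$ and smooth $\phi$ with bounded Hessian,
\begin{equation}\label{eq:FP}
    \int\phi\,\rmd(\mu_t-\mu_s)=\frac12\int_s^t\!\!\int\sigma_r^2:\nabla^2\phi\,\rmd\mu_r\,\rmd r.
\end{equation}
Let $\Gamma$ be the image of $\mu_t(\rmd x)\,\rmd t$ under $(t,x)\mapsto(t,x,\sigma_t(x))$, and denote the third coordinate by $b$.
Put $\Lambda:=\int\tr b\,\rmd\Gamma$.
By \eqref{eq:FP},
\begin{equation}\label{eq:variance}
    \int|b|^2\,\rmd\Gamma=\int|x|^2\,\rmd(\mu_1-\mu_0)<\infty.
\end{equation}

\begin{proposition}\label{prop:rigidity}
Let $\rmd X^n_t=\beta^n_t\,\rmd B^n_t$ be It\^o martingales with $\Wcal_2(\Law(X^n_t),\mu_t)\to0$ for every $t\in[0,1]$.
Then
\[
    \limsup_n\E\int_0^1\tr\beta^n_t\,\rmd t\le\Lambda.
\]
If these expectations converge to $\Lambda$, then $\Gamma^n:=\Law(U,X^n_U,\beta^n_U)\to\Gamma$ in $\Wcal_2$.
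\end{proposition}

\begin{proof}
By It\^o's isometry and \eqref{eq:variance}, $\int|b|^2\,\rmd\Gamma^n\to\int|b|^2\,\rmd\Gamma$.
The $(t,x)$-marginals converge in $\Wcal_2$, because $\E|X^n_t|^2\le\E|X^n_1|^2$ is bounded.
Thus $(\Gamma^n)$ is tight, and its second moments converge to those of $\Gamma$.
Let $\Gamma'=\Gamma'_t(\rmd x,\rmd b)\,\rmd t$ be a weak limit along a subsequence.
The $x$-marginal of $\Gamma'_t$ is $\mu_t$ for almost every $t$.

Every $f\in\Qcal_0$ has a gradient of linear growth, so the stochastic integral in It\^o's formula for $f(X^n)$ is a martingale.
Since $bb^\top:\nabla^2f\ge0$, the Portmanteau theorem gives, for $0<s<t<1$,
\[
    \frac12\int_s^t\!\!\int bb^\top:\nabla^2f(x)\,\rmd\Gamma'_r\,\rmd r
    \le\lim_n\E\bigl[f(X^n_t)-f(X^n_s)\bigr]
    =\int_s^tL_r(f)\,\rmd r.
\]
As $\Qcal_0$ is countable, $\Gamma'_t$ satisfies the hypothesis of Proposition~\ref{prop:potential}(iii) for almost every $t$.
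Integration in time yields
\[
    \int\tr b\,\rmd\Gamma'+\frac12\int\bigl|\sigma_t(x)^{-1/2}(b-\sigma_t(x))\bigr|^2\,\rmd\Gamma'\le\Lambda.
\]
By uniform integrability, the first term is the limit of $\E\int_0^1\tr\beta^n_t\,\rmd t$ along the subsequence.
This proves the upper bound.
If the limit equals $\Lambda$, the second term vanishes and $\Gamma'=\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Equation \eqref{eq:dupire} is Proposition~\ref{prop:EL}.
We apply the superposition principle~\cite[Theorem~2.5]{Tr16}.
It states that a weakly continuous curve of probability measures which satisfies \eqref{eq:FP} for all $\phi\in C_c^\infty(\R^d)$, with $\int_0^1\int|\sigma_t|^2\,\rmd\mu_t\,\rmd t<\infty$, is the curve of marginals of a solution of the corresponding martingale problem on $C([0,1];\R^d)$.
By \eqref{eq:variance}, we obtain a continuous square-integrable martingale $X$ with $X_t\sim\mu_t$ and $\rmd\langle X\rangle_t=\sigma_t^2(X_t)\,\rmd t$.
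L\'evy's theorem shows that $B:=\int\sigma_t(X_t)^{-1}\,\rmd X_t$ is a Brownian motion.
So $(X,B)$ is a calibrated solution of \eqref{eq:LV}.

Every such solution has value $\Lambda$ in \eqref{eq:mBB}.
Now apply Proposition~\ref{prop:rigidity} to a constant sequence.
It shows that every calibrated It\^o martingale has value at most $\Lambda$, with equality only if $\beta_t=\sigma_t(X_t)$ almost everywhere.
The same argument, with the first inequality of Proposition~\ref{prop:potential}(iii), gives \eqref{eq:maximal.gap}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convergence}]
If $t$ lies in the interval $[t_k,t_{k+1}]$ of the $n$-th partition, then
\[
    \E|X^n_t-X^n_{t_k}|^2\le\int|x|^2\,\rmd(\mu_{t_{k+1}}-\mu_{t_k}).
\]
Hence $\Law(X^n_t)\to\mu_t$ in $\Wcal_2$.
A calibrated solution of \eqref{eq:LV} is admissible in the problem solved by $X^n$, so $\E\int_0^1\tr\beta^n_t\,\rmd t\ge\Lambda$.
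Proposition~\ref{prop:rigidity} gives $\Gamma^n\to\Gamma$ in $\Wcal_2$.

Fix $\eps>0$.
Choose a bounded continuous matrix field $\tau$ at distance less than $\eps$ from $\sigma$ in $L^2(\mu_t(\rmd x)\,\rmd t)$, and put $Y^n:=X^n_0+\int\tau_t(X^n_t)\,\rmd B^n_t$.
Doob's inequality and the convergence of $\Gamma^n$ give
\[
    \limsup_n\E\sup_t|X^n_t-Y^n_t|^2\le4\int|b-\tau_t(x)|^2\,\rmd\Gamma\le4\eps^2.
\]
The laws of $Y^n$ are tight because $\tau$ is bounded.
As $\eps$ is arbitrary, the laws of $(X^n,B^n)$ are tight.

Let $(X,B)$ be a limit in law along a subsequence.
Then $X_t\sim\mu_t$, and $B$ is a Brownian motion in the filtration generated by $(X,B)$.
Stochastic integrals against Brownian motions converge jointly in law when the continuous adapted integrands and the integrators do~\cite[Theorem~2.2]{KuPr91}.
Therefore
\[
    \E\sup_t\Bigl|X_t-X_0-\int_0^t\tau_s(X_s)\,\rmd B_s\Bigr|^2\le4\eps^2.
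\]
Since $X_t\sim\mu_t$, the stochastic integral converges in $L^2$ to $\int\sigma_s(X_s)\,\rmd B_s$ as $\eps\downarrow0$.
Thus $(X,B)$ solves \eqref{eq:LV}.
\end{proof}

\section{Sobolev regularity and uniqueness}\label{sec:uniqueness}

The proof of Theorem~\ref{thm:uniqueness} rests on a Sobolev estimate which holds in every dimension.
The usual difference quotients are not available, because multiplication by a cutoff destroys convexity.
Instead, we shear the epigraph of the potential.
This preserves convexity and keeps one level set fixed.

\begin{proposition}[Sobolev estimate]\label{prop:sobolev}
Let $v$ and $\sigma$ be as in Proposition~\ref{prop:potential}, with $\rho,g\in C^2(D)$.
Let $K\subset D$ be a convex body on which $v$ is $M$-Lipschitz.
Suppose that $S:=\{v<0\}$ is nonempty and $\overline S\subset\interior K$.
Then, for every unit vector $\xi$, the function $\omega:=(\xi\cdot\sigma\xi)^{1/2}$ belongs to $H^1_{\rm loc}(S)$, and
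\[
    \int_Sv^2\,|\nabla\omega|^2\,\rmd x\le C.
\]
The constant depends only on $K$ and on upper bounds for $M$, $\Ecal(v)$, $\|\rho\|_{C^2(K)}$, $\|g\|_{C^2(K)}$ and $\max_K1/\rho$.
\end{proposition}

\begin{proof}
Extend $v|_K$ to an $M$-Lipschitz convex function $\tilde v$ on $\R^d$.
By convexity, $\{\tilde v<0\}=S$.
For $h\in\R^d$ with $|h|\le1/(2M)$, let $v_h(y)$ be the unique $r\in\R$ such that $\tilde v(y+hr)=r$.
We have $v_h(y)\le r$ if and only if $\tilde v(y+hr)\le r$.
So $v_h$ is convex, negative on $S$ and zero on $\partial S$.
The map $\Phi_h(x):=x-hv(x)$ is a bi-Lipschitz homeomorphism of $S$, and $v_h\circ\Phi_h=v$ there.

Put $J:=I-h\,\nabla v^\top$ and $j:=\det J=1-h\cdot\nabla v$.
Differentiating gives $\nabla v_h\circ\Phi_h=\nabla v/j$, and then $\nabla^2v_h\circ\Phi_h=j^{-1}J^{-\top}\nabla^2v\,J^{-1}$ almost everywhere.
Thus $\sigma_h:=(\nabla^2v_h)^{-1}$ satisfies
\begin{equation}\label{eq:shear}
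    \sigma_h\circ\Phi_h=j\,J\sigma J^\top.
\end{equation}
For convex $w$ on $S$, let $F(w):=\int_S\bigl(\frac12\tr(\nabla^2w)^{-1}\rho+wg\bigr)\,\rmd x$.
A change of variables gives
\[
    F(v_h)=\int_S\Bigl(\tfrac12\,j^2\tr(J\sigma J^\top)\,\rho(x-hv)+j\,v\,g(x-hv)\Bigr)\,\rmd x.
\]
The second $h$-derivatives of the integrand are bounded by $C(1+\tr\sigma)$.
Hence
\begin{equation}\label{eq:semiconcave}
    \tfrac12F(v_h)+\tfrac12F(v_{-h})\le F(v)+C|h|^2.
\end{equation}

Let $\bar v:=\frac12(v_h+v_{-h})$ and $\kappa:=1-M^2|h|^2$.
For $y\in S$ and $p\in\partial v(y)$, the subgradient inequality gives $v_{\pm h}(y)\ge v(y)/(1\mp p\cdot h)$.
Since $v(y)<0$, it follows that $\kappa\bar v\ge v$ on $S$, with equality on $\partial S$.
The function which equals $\kappa\bar v$ on $S$ and $v$ on $D\setminus S$ is therefore convex, as one checks along lines.
By Proposition~\ref{prop:potential}(i),
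\[
    F(v)\le F(\kappa\bar v)\le F(\bar v)+C|h|^2.
\]
In the last step we used that $\int_S\tr(\nabla^2\bar v)^{-1}\,\rmd x$ is bounded, by convexity and \eqref{eq:shear}.
We combine this with \eqref{eq:semiconcave}.
The terms containing $g$ cancel, and we are left with
\begin{equation}\label{eq:gap}
    \int_S\tr\Bigl[\frac{\sigma_h+\sigma_{-h}}2-\Bigl(\frac{\sigma_h^{-1}+\sigma_{-h}^{-1}}2\Bigr)^{-1}\Bigr]\,\rmd x\le C|h|^2.
\end{equation}

The difference of the arithmetic and harmonic means of positive definite matrices $A,A'$ equals $\frac12(A-A')(A+A')^{-1}(A-A')$.
By the Cauchy--Schwarz inequality, its trace is at least
\[
    \frac{(\xi\cdot(A-A')\xi)^2}{2\,\xi\cdot(A+A')\xi}
    \ge\frac12\Bigl(\sqrt{\xi\cdot A\xi}-\sqrt{\xi\cdot A'\xi}\Bigr)^2.
\]
By \eqref{eq:shear}, $\sqrt{\xi\cdot\sigma_h\xi}\circ\Phi_h=\sqrt j\,|\sigma^{1/2}J^\top\xi|$, which differs from $\omega$ by at most $C|h|\sqrt{\tr\sigma}$.
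So \eqref{eq:gap} implies
\[
    \bigl\|\omega\circ\Phi_h^{-1}-\omega\circ\Phi_{-h}^{-1}\bigr\|_{L^2(S)}\le C|h|.
\]
For $\zeta\in C_c^\infty(S)$ we have $\int(\omega\circ\Phi_h^{-1})\zeta\,\rmd y=\int\omega\,\zeta(x-hv)(1-h\cdot\nabla v)\,\rmd x$.
Letting $h\to0$ along the coordinate axes yields
\[
    \Bigl|\int_S\omega\,\partial_i(v\zeta)\,\rmd x\Bigr|\le C\|\zeta\|_{L^2(S)}.
\]
This extends to Lipschitz $\zeta$ with compact support in $S$.
The claim follows by taking $\zeta=\phi/v$ with $\phi\in C_c^\infty(S)$.
\end{proof}

The estimate controls the square root of the volatility, whereas the standard uniqueness criteria concern the volatility itself.
In the plane, passing from one to the other costs only a logarithm.

\begin{lemma}\label{lem:modulus}
Under the assumptions of Theorem~\ref{thm:uniqueness}, let $[s,t]\subset(0,1)$ and let $K\subset D$ be compact.
There is a Borel function $G:[s,t]\times K\to[0,\infty]$ with finite integral such that, for almost every $r\in[s,t]$,
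\[
    |\sigma_r(x)-\sigma_r(y)|^2\le\bigl(G(r,x)+G(r,y)\bigr)\,|x-y|^2\log\frac1{|x-y|}
\]
whenever $x,y\in K$ and $0<|x-y|\le\frac14$.
\end{lemma}

\begin{proof}
We discard a null set of times and first apply Proposition~\ref{prop:sobolev} uniformly in $r$.
The minimal values in Proposition~\ref{prop:potential} are at most $d/4+L_r(|x|^2)$, so they are bounded on $[s,t]$.
By Lemma~\ref{lem:compactness}, the normalized potentials $v_r$ have compact closure $\mathcal C$ in $\Vcal$.
The lower semicontinuity in that lemma, applied with a positive continuous weight below all $\rho_r$, shows that $\tr(\nabla^2u)^{-1}\in L^1_{\rm loc}(D)$ for every $u\in\mathcal C$.

Every $u\in\mathcal C$ is strictly convex.
This is clear if $d=1$.
If $\sigma$ is locally bounded, the $v_r$ are locally uniformly convex, uniformly in $r$, and so are their limits.
Let $d=2$ and suppose that $u$ is affine on a segment.
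After a rigid motion and subtraction of an affine function, $u\ge0$ and $u=0$ on $[-2a,2a]\times\{0\}$.
Then $u\le C|x_2|$ nearby, and convexity gives $\int_{-a}^a\partial_{11}u\,\rmd x_1\le C|x_2|$.
Since $\tr P^{-1}\ge1/P_{11}$, the Cauchy--Schwarz inequality yields $\int_{-a}^a\tr(\nabla^2u)^{-1}\,\rmd x_1\ge c/|x_2|$ for almost every small $x_2$.
This contradicts local integrability.

Fix a closed ball $\overline B(x_0,2a)\subset D$.
By compactness and strict convexity, there is $\delta>0$ such that $v_r-\ell_r\ge2\delta$ on $\partial B(x_0,a)$ for all $r$, where $\ell_r$ supports $v_r$ at $x_0$.
Proposition~\ref{prop:sobolev} applies to $v_r-\ell_r-2\delta$, and this function is at most $-\delta$ on a ball around $x_0$ which does not depend on $r$.
By covering, the functions $(\xi\cdot\sigma_r\xi)^{1/2}$ are bounded in $H^1$ on a neighborhood of $K$, uniformly in $r$.
For $d=1$ they are then also uniformly bounded there.

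Multiply such a function by a fixed cutoff equal to one on $K$, and call the result $\omega$.
The entries of $\sigma_r$ on $K$ are linear combinations of finitely many functions $\omega^2$, so it suffices to estimate these.
Let $m-1$ be the Hardy--Littlewood maximal function of $|\nabla\omega|$.
Then $m$ is bounded in $L^2(K)$ uniformly in $r$, and outside a null set,
\begin{equation}\label{eq:lusin}
    |\omega(x)-\omega(y)|\le C|x-y|\,\bigl(m(x)+m(y)\bigr).
\end{equation}
Set $m=\infty$ on that null set.
If $\omega$ is bounded, the claim follows with $G=Cm^2$.

If $d=2$, we split the Riesz potential of $|\nabla\omega|$ at a radius $a\le1$, as in~\cite{He72}.
For almost every $x\in K$,
\[
    |\omega(x)|\le C\int\frac{|\nabla\omega(y)|}{|x-y|}\,\rmd y\le Ca\,m(x)+C\sqrt{\log(e/a)}.
\]
The choice $a=1/m(x)$ gives $\omega(x)^2\le C\log(e\,m(x))$, and we enlarge the null set accordingly.
Write $\varrho=|x-y|$ and $\bar m=m(x)+m(y)$.
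If $\bar m\le\varrho^{-2}$, then \eqref{eq:lusin} gives
\[
    |\omega(x)^2-\omega(y)^2|^2\le C\varrho^2\bar m^2\log(e\bar m)\le C\bar m^2\varrho^2\log(1/\varrho).
\]
If $\bar m>\varrho^{-2}$, the left-hand side is at most $C\log^2(e\bar m)\le C\bar m\le C\bar m^2\varrho^2$.
Again $G=Cm^2$ works.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uniqueness}]
Fix $0<s<t<1$.
Let $X,Y$ solve \eqref{eq:LV} on $[s,t]$ with the same Brownian motion, with $X_s=Y_s$ and with marginals $\mu_r$.
We show that $X=Y$.

Both processes stay in $D$.
Indeed, with the gauge $p_D$ from the proof of Proposition~\ref{prop:EL}, $1-p_D(X)$ is a nonnegative continuous supermartingale.
It is positive at time $t$, so it never vanishes.

Let $K\subset D$ be compact and put $Z:=|X-Y|^2$.
Let $\tau$ be the first time in $[s,t]$ at which $X$ or $Y$ lies outside $\interior K$ or $Z=1/16$, with $\tau=t$ if there is none.
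For $0<\eps<1/4$, the function
\[
    \Psi_\eps(z):=\int_\eps^{z+\eps}\frac{\rmd u}{u\log(1/u)}
\]
is increasing and concave on $[0,1/16]$, and $\Psi_\eps'(z)\,z\log(1/z)\le1$ there.
It\^o's formula and Lemma~\ref{lem:modulus} give, for $r\in[s,t]$,
\[
    \E\,\Psi_\eps(Z_{r\wedge\tau})
    \le\E\int_s^\tau\Psi_\eps'(Z_u)\,|\sigma_u(X_u)-\sigma_u(Y_u)|^2\,\rmd u
    \le\int_s^t\!\!\int_KG(u,x)\rho_u(x)\,\rmd x\,\rmd u<\infty.
\]
As $\eps\downarrow0$, $\Psi_\eps(z)\to\infty$ for every $z>0$.
Hence $Z=0$ up to time $\tau$.
Letting $K\uparrow D$ gives $X=Y$ on $[s,t]$.

By Theorem~\ref{thm:main}, any two optimizers of \eqref{eq:mBB} are calibrated solutions of \eqref{eq:LV}.
For both, the position at time $s$ and the subsequent Brownian increments are independent and have the same laws.
Couple the two solutions on $[s,t]$ so that these variables agree and the solutions are conditionally independent given them.
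This is the Yamada--Watanabe construction~\cite[Section~5.3.D]{KaSh91}.
It produces two solutions driven by one Brownian motion, and it preserves the law of each solution, hence also the marginals.
By the above, the two solutions coincide.
Being conditionally independent, they are both given by the same measurable function of $X_s$ and $(B_r-B_s)_{s\le r\le t}$.

This gives the asserted representation of $X_t$, and the Markov property follows from independence of the Brownian increments.
Letting $s\downarrow0$ and $t\uparrow1$, continuity of the paths gives uniqueness of the law of $(X,B)$.
Convergence of the Bass interpolations now follows from Theorem~\ref{thm:convergence}.
\end{proof}

\end{document}
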